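\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[]{Sharp maximal estimates for the Schr\"odinger equation on the cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Carleson's convergence problem for the free Schr\"odinger equation on the cylinder $\R\times\T$. The critical Sobolev exponent is shown to be $1/3$, as for the plane, rather than $1/2$, as for the two-dimensional torus. More generally, we find the optimal regularity for the local $L^p$ maximal estimate for every $p$, up to the endpoint. The proof combines a slicewise count of the cubes on which the solution is large with the Furstenberg set theorem and polynomial partitioning.
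\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/2\pi\Z$. On the cylinder $\R\times\T$, the solution of $i\partial_tu+\Delta u=0$ with initial datum $f$ is
$$
e^{it\Delta}f(x,y)=\frac1{4\pi^2}\sum_{k\in\Z}\int_\R
e^{i(x\xi+yk-t(\xi^2+k^2))}\widehat f(\xi,k)\,d\xi .
$$
This paper concerns the maximal estimate
\begin{equation}\label{eq:max}
\Big\|\sup_{0\le t\le1}|e^{it\Delta}f|\Big\|_{L^p([0,1]\times\T)}
\lesssim\|f\|_{H^s(\R\times\T)}
\end{equation}
and the limit
\begin{equation}\label{eq:conv}
\lim_{t\to0^+}e^{it\Delta}f(x,y)=f(x,y)
\quad\text{for almost every }(x,y)\in\R\times\T .
\end{equation}
Put
$$
s(p)=\max\Big\{\frac13,\ 1-\frac2p\Big\}.
$$

\begin{theorem}\label{th1}
Let $1\le p\le\infty$. The estimate \eqref{eq:max} is true for $s>s(p)$ and false for $s<s(p)$.
\end{theorem}

\begin{theorem}\label{th2}
\begin{enumerate}[(i)]
\item If $s>1/3$, then \eqref{eq:conv} holds for every $f\in H^s(\R\times\T)$.
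\item If $0\le s<1/3$, there are $f\in H^s(\R\times\T)$ and times $t_j\to0^+$ such that the sequence $e^{it_j\Delta}f$ is unbounded at every point of a set of positive measure.
\end{enumerate}
\end{theorem}

\begin{remark}
The main case is $p=3$. For data with $|\xi|\le L$ and $|k|\le N$, Lemma \ref{le:short} bounds the maximal function over times $|t|\le1/L$ by $N^{1/3+\varepsilon}$, uniformly in $1\le L\le N$. The cases $L=N$ and $L=1$ follow from known results on $\R^2$ and on $\T$. The difficulty lies between them, where a wave winds $N/L$ times around the cylinder before it leaves the region $0\le x\le1$.
\end{remark}

\begin{remark}
The endpoint $s=s(p)$ is not decided here. Waveguides of higher dimension are not treated.
\end{remark}

The convergence problem goes back to Carleson \cite{C}. On the line the threshold is $1/4$, by his work and that of Dahlberg and Kenig \cite{DK}. On $\R^n$ it is $n/(2(n+1))$. Necessity is due to Bourgain \cite{B}, and sufficiency to Du, Guth and Li \cite{DGL} for $n=2$ and to Du and Zhang \cite{DZ} for $n\ge3$. The planar endpoint has been announced in \cite{O}.

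Periodic waves return to their starting region, and this can raise the threshold. Moyua and Vega \cite{MV} proved convergence on $\T$ for $s>1/3$, and Compaan, Luc\`a and Staffilani \cite{CLS} proved it on $\T^d$ for $s>d/(d+2)$. For $d\ge2$ the latter exponent was recently shown to be optimal by Cen, Gao and Zhang \cite{CGZ} and by Gottlieb Fenves and Tan \cite{GT}. The thresholds for $\R^2$ and $\T^2$ are therefore $1/3$ and $1/2$.

Bhimani and Choudhary \cite{BC} studied the problem on $\R^n\times\T^m$ and obtained sufficient and necessary conditions which do not meet. On $\R\times\T$, the best earlier sufficient condition known to us is $s>1/2$. It follows from the $L^4$ Strichartz estimate of Takaoka and Tzvetkov \cite{TT}. Theorem \ref{th2} closes the gap for the cylinder.

A related counting argument is used by Chen and Tang \cite{CT1,CT2}. They sort unit cubes by amplitude and by the number of selected cubes in a vertical column. That number bounds the density which enters a fractal restriction estimate. On the cylinder, density in three-dimensional balls is too coarse: the estimate of \cite{DGL} on the universal cover loses a factor $(N/L)^{1/6}$. We recover this factor by counting separately in each slice $x=\mathrm{const}$, and in tilted columns of all sizes. The proof has the following steps.

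\begin{enumerate}[(1)]
\item The maximal function selects one point in each vertical column. Every slice $x=\mathrm{const}$ of the selected set is then one-dimensional. Proposition \ref{pr:plane} gives a broad $L^3$ estimate on such planar sets. The closest published result is that of Wu \cite{W}, with exponent $18/5$, which rests on the incidence estimate of Wang and Wu \cite{WW}. We need the exponent $3$ exactly and include a full proof. The column counts are constrained by the Furstenberg set theorem of Ren and Wang \cite{RW}, and the constraints at different scales are combined by Mann's theorem \cite{M}. The use of uniform sets and branching functions follows \cite{OS,RW}.

\item Proposition \ref{pr:strip} treats Euclidean solutions with frequencies in a strip of width $\rho$, and gains a factor $\rho^{1/2}$ in the cube of the broad $L^3$ norm. The proof is the polynomial partitioning argument of \cite{G1,DGL}, carried out in the coordinates $(x/\rho,y,t)$. The planar estimate controls the tangential term.

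\item With $\rho=L/N$, this gain cancels the cost of lifting a periodic solution to the plane. A broad--narrow decomposition in the periodic frequency, followed by the time localization of Lee \cite{L}, gives the positive results.

\item The necessity of $s\ge1/3$ is already suggested by Bourgain's planar example. On the cylinder it has an elementary proof: a single wave packet moving along a helix sweeps out a fixed area.
\end{enumerate}

Section \ref{s2} contains the quoted results and two combinatorial lemmas. The weighted estimates are proved in Section \ref{s3}. Sections \ref{s4} and \ref{s5} give the positive and negative parts of the theorems.

\section{Preliminaries}\label{s2}

A positive measure $\nu$ on $\R^2$ is \emph{one-dimensional} if $\nu(B(z,r))\le r$ for all $z$ and all $r\ge1$. A measure on $\R^3$ has \emph{one-dimensional slices} if $d\mu=d\mu_x(y,t)\,dx$ with every $\mu_x$ one-dimensional.

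For a positive integer $K$, the letter $\tau$ runs over the $K$ intervals $[j/K,(j+1)/K)$ in $[0,1)$, unless stated otherwise. For a family $v=(v_\tau)$ we write $\|v\|^2=\sum_\tau\|v_\tau\|_2^2$. Following \cite{G2,W}, let $\Br_Av(z)$ be the $\lceil A\rceil$-th largest of the numbers $|v_\tau(z)|$, or zero if $A>K$. Then
\begin{equation}\label{eq:br}
\Big|\sum_\tau v_\tau\Big|\le A\max_\tau|v_\tau|+K\Br_Av,
\qquad
\Br_A(v+v')\le\Br_{A/2}v+\Br_{A/2}v'.
\end{equation}
Changing every $v_\tau$ by at most $\varepsilon$ changes $\Br_Av$ by at most $\varepsilon$.

\begin{lemma}[Du--Guth--Li \cite{DGL}]\label{le:DGL}
If $f\in L^2(\R^2)$ has Fourier support in $B(0,10)$, then
$$
\Big\|\sup_{|t|\le R}|e^{it\Delta}f|\Big\|_{L^3(B(0,R))}
\lesssim_\varepsilon R^\varepsilon\|f\|_2,\qquad R\ge1 .
$$
\end{lemma}

Write $|P|_\Delta$ for the $\Delta$-covering number of $P$. A nonempty bounded set $P$ is a $(\Delta,s,C)$-set if $|P\cap B(z,r)|_\Delta\le Cr^s|P|_\Delta$ for all $z$ and $\Delta\le r\le1$.

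\begin{lemma}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{le:RW}
For $s\in(0,1]$, $t\in(0,2]$ and $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds for small $\Delta$. Let $\mathcal P$ be a $(\Delta,t,\Delta^{-\varepsilon'})$-set of $\Delta$-squares in the unit square, and let $\mathcal T$ be a family of $\Delta$-tubes of bounded slope. Suppose that each square of $\mathcal P$ meets a subfamily of $\mathcal T$ whose slopes form a $(\Delta,s,\Delta^{-\varepsilon'})$-set. Then
$$
\#\mathcal T\ge\Delta^{-s-\min\{t,(s+t)/2,1\}+\varepsilon}.
$$
\end{lemma}

\begin{lemma}\label{le:alg}
The following hold in $\R^3$ for $D\ge1$.
\begin{enumerate}[(i)]
\item \cite[Corollary 1.7]{G1} For every nonnegative integrable function there is a product of nonsingular polynomials, of total degree $O(D)$, such that each component of the complement of its zero set carries a fraction $O(D^{-3})$ of the integral.
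\item \cite[Lemma 5.7]{G2} Let $Z$ be the zero set of a nonsingular polynomial of degree $O(D)$, and let $T$ be a cylinder of radius $r$. The points of $Z\cap T$ at which the tangent plane makes an angle greater than $\vartheta$ with $T$ are covered by $O(D^3)$ balls of radius $O(r/\vartheta)$.
\item \cite{Wo} For $r\le S$, the $r$-neighbourhood of such a $Z$ has volume $O(D^3rS^2)$ in any ball of radius $S$.
\end{enumerate}
\end{lemma}

The next lemma is a standard pigeonholing statement.

\begin{lemma}\label{le:unif}
Let $n$ maps be given on a finite set $\Omega$, and put $\Lambda=4n(2+\log_2\#\Omega)^n$. There is $\Omega'\subset\Omega$ with $\#\Omega'\ge\Lambda^{-1}\#\Omega$ on which the nonempty fibres of each map have the same size up to a factor $\Lambda$.
\end{lemma}

\begin{proof}
Pigeonholing gives a subset $\Omega_1$, of proportion $\beta\ge(2+\log_2\#\Omega)^{-n}$, such that all fibres of the $i$-th map which meet $\Omega_1$ have size in $[m_i,2m_i)$ in $\Omega$. There are at most $\#\Omega/m_i$ of them. Repeatedly delete from $\Omega_1$ any such fibre which has fewer than $\beta m_i/(2n)$ remaining elements. At most half of $\Omega_1$ is deleted.
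\end{proof}

Mann's theorem \cite{M} states that if two sets of nonnegative integers contain $0$ and have Schnirelmann densities $\theta_1$ and $\theta_2$, then their sum has Schnirelmann density at least $\min\{1,\theta_1+\theta_2\}$. We need a version for functions.

\begin{lemma}\label{le:mann}
Let $f_1,f_2,f_3:[0,\ell]\to[0,1]$ be measurable. Suppose that $\int_0^tf_i\ge\theta_it$ for $0\le t\le\ell$, where $\theta_i>0$ and $\theta_1+\theta_2+\theta_3>1$. Then
$$
\min_if_i(x_i)>0\quad\text{and}\quad\sum_if_i(x_i)>1
$$
on a set of positive area in the triangle $x_i\ge0$, $x_1+x_2+x_3=\ell$.
\end{lemma}

\begin{proof}
Take $\ell=1$ and suppose that the set is null. By approximate continuity, $\sum f_i(x_i)\le1$ for every triple of Lebesgue points in $(0,1)$ with $\sum x_i=1$ and $f_i(x_i)>0$. Fix a small $\varepsilon>0$. Choose compact sets $F_i$ of Lebesgue points, on which $f_i$ is positive and continuous, with $\int_{[0,1]\setminus F_i}f_i<\varepsilon$. For a large integer $Q$, compactness gives
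\begin{equation}\label{eq:comp}
\sum f_i(x_i)\le1+\varepsilon
\quad\text{if }x_i\in F_i\text{ and }\Big|\sum x_i-1\Big|\le3/Q .
\end{equation}
Let $m_{ij}$ be the maximum of $f_i1_{F_i}$ on $[j/Q,(j+1)/Q]$, and set
$$
B_i=\{jQ+r:0\le j<Q,\ 1\le r\le(m_{ij}-\varepsilon)Q\}\cup\{n:n\ge Q^2\}\subset\Z .
$$
Then $Q^2\notin B_1+B_2+B_3$. Indeed, if $Q^2=\sum(j_iQ+r_i)$, then \eqref{eq:comp} gives $0<\sum r_i<Q$, although $Q$ divides $\sum r_i$.

Let $B_i'=\{n:n-1,n\in B_i\}$. For large $Q$ and all $n\ge0$,
$$
\#(B_i'\cap[0,n))\ge\theta_in-3\varepsilon Q^2 .
$$
Fix $0<\theta_i'<\theta_i$, independent of $\varepsilon$, with $\sum\theta_i'>1$. Let $n=a_i$ minimize $\#(B_i'\cap[0,n))-\theta_i'n$. Then $a_i\le3\varepsilon Q^2/(\theta_i-\theta_i')\le Q^2/3$, and $\#(B_i'\cap[a_i,a_i+n))\ge\theta_i'n$ for all $n\ge1$. In particular $a_i-1\in B_i$. So the nonnegative part of $B_i-(a_i-1)$ contains $0$ and has Schnirelmann density at least $\theta_i'$. By Mann's theorem, the sum of these three sets contains $Q^2-\sum(a_i-1)$. This is a contradiction.
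\end{proof}

\section{Local weighted estimates for the Schr\"odinger equation}\label{s3}

\subsection{One-dimensional measures in the plane}

Let $\phi$ be a real quadratic polynomial with $|\phi''|\ge1$ and $|\phi'|+|\phi''|\lesssim1$ on $[-1,2]$. Points of the plane are written $z=(y,t)$.

\begin{proposition}\label{pr:plane}
Let $\varepsilon>0$, $W\ge1$ and $A\ge W^\varepsilon$. Suppose that $v_\tau\in L^2(\R^2)$ has Fourier support in
$$
\{(k,\omega):k\in2\tau,\ |\omega-\phi(k)|\le W^{-1}\}.
$$
Then, for every one-dimensional measure $\nu$,
$$
\int(\Br_Av)^3\,d\nu\lesssim_\varepsilon K^5W^\varepsilon\big(W^{-1/2}\|v\|\big)^3 .
$$
\end{proposition}

\begin{proof}
\step{Step 1: Sorting the unit squares.}
Normalize $\|v\|^2=W$. For a lattice unit square $q$, let $\lambda(q)=\sup_q\Br_Av$. Bernstein's inequality gives $\lambda(q)\lesssim1$ and $\sum_q\lambda(q)^2\lesssim W$. This settles the case $K\ge W^{1/3}$ and the case of bounded $W$.

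Suppose then that the proposition fails along a sequence with $W\to\infty$ and $W^\varepsilon\le K\le W^{1/3}$. All limits below are taken along a fixed free ultrafilter, and $\log$ means $\log_W$. Put $\delta=\lim\log K$. Replacing $A$ by $A/10$, we may keep only every tenth interval $\tau$, so that the Fourier supports are separated. We now write $v=\sum v_\tau$.

The squares with $\lambda(q)\le W^{-1}$ or $\nu(q)\le W^{-1}$ contribute $O(1)$. Sort the others by the dyadic sizes of $\lambda(q)$ and $\nu(q)$, and let $X$ be the class with the largest contribution. It consists of $O(W^3)$ squares of comparable measure, with $\lambda(q)\sim\lambda$. Put $\Phi=-2\lim\log\lambda$. It is enough to prove
\begin{equation}\label{eq:goal}
\lim\log\nu(X)\le\tfrac32\Phi+\delta ,
\end{equation}
since the integral is then at most $KW^{o(1)}$. We identify each square with its lower left corner.

\step{Step 2: A tree of frequencies.}
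Let $\eta=1/(2M)$, where the integer $M$ tends to infinity slowly. We write $\lessapprox$ for an inequality with a loss $(C_M\ln W)^{C_M}$, and choose $M$ so that these losses are $W^{o(M^{-10})}$. Decreasing $W$ by a factor at most $4^M$, we may assume that $W^\eta$ is a power of two. Until Step 5, the parameters $b,c,w$ are multiples of $\eta$.

An interval of \emph{level} $c$ is a dyadic interval of length $W^{-c}$. Given $z=(y,t)$ and a frequency $k$, let $k_c$ be the left endpoint of the interval of level $c$ containing $k$, and let $t_b=W^b\lfloor W^{-b}t\rfloor$. For $0\le c\le w$ and $w+c\le1$, define
$$
U(w,c)=\Big(k_c,\ t_{w+c},\ \big\lfloor W^{-w}\big(y+(t-t_{w+c})\phi'(k_c)\big)\big\rfloor\Big).
$$
A value of $U(w,c)$ specifies an interval of level $c$ and a parallelogram of width $W^w$ and length $W^{w+c}$ in the corresponding direction. We call it a \emph{column}. Directly from the definition:
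\begin{enumerate}[(a)]
\item if $w'\le w$ and $c'\ge c$, then $U(w',c')$ and $t_{w+c}$ determine $U(w,c)$ up to $O(1)$ choices;
\item the pairs $(U(w,c),t_{w+c-\eta})$ and $(U(w,c-\eta),k_c)$ determine each other up to $O(1)$ choices.
\end{enumerate}

For an interval $\theta$ of level $c\le1/2$ with left endpoint $k_\theta$, let $v_\theta$ be the part of $v$ with $k\in\theta$. Put $m(c)=2+3(\frac12-c)/\eta$ and
$$
|(y,t)|_\theta=W^{-c}|y+t\phi'(k_\theta)|+W^{-2c}|t|,\qquad
\|G\|_{z,\theta}=\sup_{z'}\frac{|G(z+z')|}{(1+|z'|_\theta)^{m(c)}} .
$$
If $G$ is a sum of some of the $v_{\theta'}$ with $\theta'\subset\theta$, the reproducing formula gives
\begin{equation}\label{eq:peetre}
\|G\|_{z,\theta}^2\lessapprox W^{-3c}\int|G(z')|^2(1+|z'-z|_\theta)^{-2m(c)}\,dz' .
\end{equation}

We attach a tree of intervals to each $z\in X$. Let $c_*$ be the first level with $W^{-c_*}\le1/K$. Each $v_\tau$ is a sum of $O(W^\eta)$ functions $v_\theta$ of level $c_*$, and different $\tau$ use different $\theta$. So there is a class of $\gtrapprox A$ intervals of level $c_*$ for which the numbers $\|v_\theta\|_{z,\theta}$ are comparable and $\gtrapprox W^{-\eta}\lambda$. These form the first generation.

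Suppose that $\theta$, of level $c-\eta$, belongs to the tree. Let $z^*$ be the centre of the column $U(c,c-\eta)$ determined by $z$ and $\theta$. Sort the subintervals $\theta'\subset\theta$ of level $c$ by the dyadic size of $\|v_{\theta'}\|_{z^*,\theta'}$. Since $|z-z^*|_{\theta'}\lesssim1$ and $|\cdot|_{\theta'}\lesssim|\cdot|_\theta$, we have
\begin{equation}\label{eq:child}
\|v_{\theta'}\|_{z,\theta}\lessapprox\|v_{\theta'}\|_{z,\theta'}\approx\|v_{\theta'}\|_{z^*,\theta'} .
\end{equation}
The subintervals for which this is below $W^{-1}\|v_\theta\|_{z,\theta}$ may be ignored, which leaves $O_M(\ln W)$ classes. For one class $\Theta$, the sum $v_\Theta=\sum_{\theta'\in\Theta}v_{\theta'}$ satisfies
\begin{equation}\label{eq:class}
\|v_\Theta\|_{z,\theta}\gtrapprox\|v_\theta\|_{z,\theta}.
\end{equation}
Its members are the children of $\theta$. Continue to level $1/2$.

Choose $z\in X$ uniformly at random and descend its tree, choosing uniformly at each generation. Record the dyadic amplitude $a_c$ and the dyadic cardinality $n_c$ of the class at each level $c_*\le c\le1/2$. Fix the most probable record. Let $\Omega$ be the set of pairs $(z,k)$ with this record, where $k$ is the left endpoint of the last interval. Then
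\begin{equation}\label{eq:omega}
\#\Omega\gtrapprox\#X\prod_cn_c,\qquad n_{c_*}\gtrapprox W^\varepsilon,\qquad a_{c_*}\gtrapprox W^{-\eta}\lambda .
\end{equation}

\step{Step 3: Counting in columns.}
Apply Lemma \ref{le:unif} to all tuples formed from the maps $z$, $k_c$, $t_b$ and $U(w,c)$ on $\Omega$. For such tuples put
$$
H(U)=\log\#U(\Omega'),\qquad H(U\mid U')=H(U,U')-H(U').
$$
By uniformity, every value of $U'$ is compatible with $\approx W^{H(U\mid U')}$ values of $U$. In particular, conditioning on more information decreases $H$. The relations in Steps 3 and 4 hold up to errors $o(M^{-8})$, which we omit.

Let $h(w,c)=H(U(w,c))$, and define four numbers in $[0,\eta]$:
\begin{align*}
\kappa(w,c)&=H\big(t_{w+c-\eta}\mid U(w,c)\big),&
\alpha(w,c)&=H\big(U(w-\eta,c)\mid U(w,c),t_{w+c-\eta}\big),\\
\sigma(w,c)&=H\big(k_c\mid U(w,c-\eta)\big),&
\sigma_0(c)&=H\big(k_c\mid z,k_{c-\eta}\big).
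\end{align*}
Thus $\kappa$ counts the occupied time intervals in a column, $\alpha$ counts the occupied positions across it, and $\sigma$ counts directions. By (a) and (b),
\begin{gather}
h(w-\eta,c)-h(w,c)=\alpha(w,c)+\kappa(w,c),\label{eq:h1}\\
h(w,c)-h(w,c-\eta)=\sigma(w,c)-\kappa(w,c),\label{eq:h2}\\
\kappa(w,c)\ge\kappa(w-\eta,c+\eta),\qquad
\sigma(w,c)\ge\sigma(w-\eta,c),\qquad\sigma(w,c)\ge\sigma_0(c).\label{eq:mono}
\end{gather}
A node of a tree has at most $2n_c$ children. Comparing this with \eqref{eq:omega} gives
\begin{equation}\label{eq:full}
H(z)=\log\#X,\qquad\sum_{c\le c_*}\sigma_0(c)\ge\varepsilon,\qquad
\sigma_0(c)=\log n_c\quad(c>c_*).
\end{equation}
The squares in one column $U(b,0)$ have total measure $O(W^b)$. As the squares of $X$ have comparable measure,
\begin{equation}\label{eq:cover}
\log\nu(X)\le b+h(b,0)\qquad(0\le b\le1).
\end{equation}

Define $\Lambda(c)=\eta$ for $0<c\le c_*$, and
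$$
\Lambda(c)=\eta+\sigma_0(c)+2\log(a_c/a_{c-\eta})\qquad(c_*<c\le\tfrac12).
$$
We claim that
\begin{equation}\label{eq:wave}
\Lambda(c)\ge\max\{\eta-\sigma_0(c),\ \alpha(c,c-\eta)\},\qquad
h(\tfrac12,\tfrac12)+\tfrac12+2\log a_{1/2}\le0 .
\end{equation}
The first assertion is trivial for $c\le c_*$. For $c>c_*$, \eqref{eq:child} and \eqref{eq:class} give $a_{c-\eta}\lessapprox n_ca_c$, which is the bound $\Lambda(c)\ge\eta-\sigma_0(c)$.

For the other bound, fix a value of $(U(c,c-\eta),t_{2c-2\eta})$. It determines $\theta$, the class $\Theta$, and a parallelogram $Q$ of width $W^c$ and length $W^{2c-2\eta}$. Choose a point $z_l$ from each compatible column $U(c-\eta,c-\eta)$. Let $|\cdot|_Q$ be the norm adapted to $Q$, and put $w_Q=(1+|\cdot-z_1|_Q)^{-2m(c)-3}$. The unit $|\cdot|_\theta$-balls about the $z_l$ have bounded overlap. By \eqref{eq:peetre} and local $L^2$ orthogonality in $y$ at scale $W^c$,
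$$
\sum_l\|v_\Theta\|_{z_l,\theta}^2
\lessapprox W^{-3(c-\eta)}\int|v_\Theta|^2w_Q
\lessapprox W^{-3(c-\eta)}\sum_{\theta'\in\Theta}\int|v_{\theta'}|^2w_Q
\lessapprox W^\eta n_ca_c^2 .
$$
The last step uses $|\cdot|_{\theta'}\lesssim|\cdot|_Q$. By \eqref{eq:class}, the left side is $\gtrapprox W^{\alpha(c,c-\eta)}a_{c-\eta}^2$. This proves the first assertion of \eqref{eq:wave}. The second follows by summing \eqref{eq:peetre} over the columns $U(\frac12,\frac12)$ and using $\|v\|_2^2\approx W$.

\step{Step 4: A potential.}
For $0\le w\le b\le1$, put
$$
\chi_w(b)=\kappa(w',b-w'),\qquad w'=\max\{w,\eta\lceil b/2\eta\rceil\},
$$
when $b>0$, and
$$
\Gamma(w,b)=h(w,0)-\sum_{w<b'\le b}\chi_w(b').
$$
By \eqref{eq:mono}, $\chi_w(b)$ is nondecreasing in $w$. By \eqref{eq:h2}, for $c\le w$,
$$
\Gamma(w,w+c)=h(w,c)-\sum_{0<c'\le c}\sigma(w,c').
$$
If $0\le c<w$ and $w+c\le b$, these two facts, \eqref{eq:h1} and \eqref{eq:mono} give
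\begin{equation}\label{eq:gamma}
\Gamma(w-\eta,b)-\Gamma(w,b)
\ge\Gamma(w-\eta,w-\eta+c)-\Gamma(w,w+c)-\kappa(w,c)\ge\alpha(w,c).
\end{equation}
Define
$$
V(w,b)=w+\Gamma(w,b)+\sum_{w<c\le1/2}\big(\Lambda(c)-\alpha(c,c-\eta)\big).
$$
Let $\zeta_b(w)$ be the least of the numbers $\eta-\alpha(w,c)$, where $0\le c<w$ and $w+c\le b$, together with $\sigma_0(w)$ if $2w\le b$. Then
\begin{equation}\label{eq:V1}
V(w,b)-V(w-\eta,b)\le\zeta_b(w),\qquad V(w,b-\eta)-V(w,b)=\chi_w(b).
\end{equation}
Here the bound by $\eta-\alpha(w,c)$ follows from \eqref{eq:gamma} and $\Lambda(w)\ge\alpha(w,w-\eta)$. The bound by $\sigma_0(w)$ follows from \eqref{eq:gamma} with $c=w-\eta$ and $\Lambda(w)\ge\eta-\sigma_0(w)$.

Next, \eqref{eq:h1} and \eqref{eq:h2} give
$$
h(c-\eta,c-\eta)-h(c,c)=\chi_0(2c-\eta)+\chi_0(2c)+\alpha(c,c-\eta)-\sigma(c,c).
$$
Sum over $c$ and use \eqref{eq:mono} and \eqref{eq:wave}. We obtain
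\begin{equation}\label{eq:V2}
V(0,1)\le h(\tfrac12,\tfrac12)+\sum_c\big(\Lambda(c)-\sigma_0(c)\big)\le-2\log a_{c_*},
\qquad V(b,b)\ge b+h(b,0).
\end{equation}

\step{Step 5: The incidence constraint.}
Extend all these quantities to real parameters by rounding. Take the limits of $h$ and $V$. Take the weak-$*$ limits of $\alpha/\eta$, $\kappa/\eta$, $\sigma/\eta$, $\sigma_0/\eta$ and, for each $b$ and $w$, of $\zeta_b/\eta$ and $\chi_w/\eta$. We keep the same letters for the limits and attach a subscript $W$ to the earlier quantities. The weak-$*$ limits have values in $[0,1]$.

The function $h$ is Lipschitz on the triangle $0<c<w$, $w+c<1$, and the convergence to it is uniform. By \eqref{eq:h1} and \eqref{eq:h2}, $-\partial_wh=\alpha+\kappa$ and $\partial_ch=\sigma-\kappa$ almost everywhere. We claim that
\begin{equation}\label{eq:furst}
\alpha\ge\min\{\kappa+\sigma,1\}\quad\text{almost everywhere on }\{\kappa>0,\ \sigma>0\}.
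\end{equation}
Fix a point $(w,c)$ of this set which is a Lebesgue point of $\sigma$ and at which $h$ is differentiable with the stated derivatives. Let $\gamma$ be small and $\Delta=W^{-\gamma}$. Map one occupied column $U(w+\gamma,c)$ affinely onto the unit square. Its columns $U(w,c)$ become $\Delta$-squares, and its columns $U(w,c+\gamma)$ become $\Delta$-tubes. Each element of $\Omega'$ gives an incidence between its square and its tube.

In what follows, $0\le\gamma'\le\gamma$, and $o(\gamma)$ refers to $\gamma\to0$ after the limit in $W$. A column $U(w+\gamma',c)$ contains $W^{(\alpha+\kappa)\gamma'+o(\gamma)}$ of the squares. So the squares form a $(\Delta,\alpha+\kappa,W^{o(\gamma)})$-set. For every $w'\in[w-2\gamma,w-\gamma]$, the chain rule and (a) give
$$
H\big(k_{c+\gamma'}\mid U(w,c)\big)\ge\sum_{c<c'\le c+\gamma'}\sigma_W(w',c').
$$
Averaging in $w'$ shows that the left side is at least $\sigma\gamma'-o(\gamma)$. By uniformity, the slopes of the tubes through each square form a $(\Delta,\sigma,W^{o(\gamma)})$-set. The logarithm of the number of tubes is
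$$
h(w,c+\gamma)-h(w+\gamma,c)=(\alpha+\sigma)\gamma+o(\gamma).
$$
Lemma \ref{le:RW} now gives $\alpha\ge\min\{\alpha+\kappa,(\alpha+\kappa+\sigma)/2,1\}$. Since $\kappa>0$, this is \eqref{eq:furst}.

Fix $0\le w<b\le1$. The definitions and \eqref{eq:mono} imply, almost everywhere in the indicated ranges,
\begin{equation}\label{eq:lim}
\begin{aligned}
\zeta_b(x)&\le1-\alpha(x,c)&&(x+c<b),&\qquad\zeta_b(x)&\le\sigma_0(x)&&(2x<b),\\
\chi_w(x+c)&\le\kappa(x,c)&&(x>w),&\sigma_0(c)&\le\sigma(x,c).&&
\end{aligned}
\end{equation}
It follows that, for almost every $(x,x')$ with $x>w$, $x'>0$ and $x+x'<b$,
\begin{equation}\label{eq:triple}
\min\{\zeta_b(x),\zeta_1(x'),\chi_w(x+x')\}>0
\ \Longrightarrow\ \zeta_b(x)+\zeta_1(x')+\chi_w(x+x')\le1 .
\end{equation}
Indeed, if $x>x'$, the three numbers are bounded by $1-\alpha$, $\sigma$ and $\kappa$ at the point $(x,x')$. If $x<x'$, they are bounded by $\sigma$, $1-\alpha$ and $\kappa$ at $(x',x)$. In both cases \eqref{eq:furst} applies and gives $\alpha\ge\kappa+\sigma$.

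By \eqref{eq:full}, $\sigma_0>0$ on a subset of $(0,\delta)$ of positive measure. For almost every $c$ in this subset, \eqref{eq:furst} and \eqref{eq:lim} give $\zeta_b(x)+\chi_w(x+c)\le1$ for almost every $x\in(\max\{w,c\},b-c)$. Integration yields
\begin{equation}\label{eq:pair}
\int_w^b\zeta_b+\int_w^b\chi_w\le b-w+2\delta .
\end{equation}

\step{Step 6: The choice of scale.}
By \eqref{eq:omega}, \eqref{eq:V1} and \eqref{eq:V2}, we have $V(0,1)\le\Phi$ and, for $0\le t\le b-w$,
\begin{equation}\label{eq:moves}
V(w+t,b)\le V(w,b)+\int_w^{w+t}\zeta_b,\qquad
V(w,b-t)\le V(w,b)+\int_{b-t}^b\chi_w .
\end{equation}
Let $F(x)=\int_0^x\zeta_1$, and let $\vartheta$ be the left derivative of the greatest convex minorant of $F$ on $[0,1]$. Then $\vartheta$ is nondecreasing with values in $[0,1]$. Since $V(1,1)\ge1$, \eqref{eq:moves} gives
\begin{equation}\label{eq:mass}
\int_0^1\vartheta=F(1)\ge1-\Phi .
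\end{equation}

Fix $\varepsilon_1>0$. Call $(w,b)$ \emph{good} if
$$
V(w,b)\le\Phi+\int_{b-w}^1\Big(\frac{1-\vartheta}2+\varepsilon_1\Big).
$$
The pair $(0,1)$ is good. Order pairs by increasing $w$ and decreasing $b$. By \eqref{eq:moves}, the limit of a chain of good pairs is good. So there is a maximal good pair $(w,b)$. Put $\ell=b-w$.

Suppose that $\ell>0$ and $\vartheta(\ell)>0$. Put
$$
\theta_1=\theta_2=\frac{1-\vartheta(\ell)}2+\varepsilon_1,\qquad
\theta_3=\max\Big\{\vartheta(\ell)-\varepsilon_1,\frac{\vartheta(\ell)}2\Big\}.
$$
By maximality and the monotonicity of $\vartheta$, both integrals in \eqref{eq:moves} exceed $\theta_1t$ for $0<t\le\ell$. Let $x_0$ minimize $F(x)-\theta_3x$ on $[0,1]$. Then $\int_{x_0}^{x_0+t}\zeta_1\ge\theta_3t$, and $x_0<\ell$ because $\theta_3<\vartheta(\ell)$. As $\theta_1+\theta_2+\theta_3>1$, Lemma \ref{le:mann} applies on $[0,\ell-x_0]$ to
$$
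\zeta_b(w+\cdot),\qquad\chi_w(b-\cdot),\qquad\zeta_1(x_0+\cdot).
$$
Its conclusion contradicts \eqref{eq:triple}.

Hence $\ell=0$, or $\vartheta=0$ on $(0,\ell]$. By \eqref{eq:pair} and \eqref{eq:moves}, one of $V(b,b)$ and $V(w,w)$ is at most
$$
V(w,b)+\frac\ell2+\delta\le\Phi+\frac12\int_0^1(1-\vartheta)+\varepsilon_1+\delta
\le\frac32\Phi+\varepsilon_1+\delta ,
$$
where we used \eqref{eq:mass}. Together with \eqref{eq:cover} and \eqref{eq:V2}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Frequencies in a thin strip}

In this subsection $\delta>0$ is small, $R$ is large in terms of $\delta$, and
$$
K=\lceil R^\delta\rceil,\qquad R^{-1}\le\rho\le K^{-2}.
$$
We consider families $u_\tau=e^{it\Delta}f_\tau$ with $f_\tau\in L^2(\R^2)$, and measures $\mu$ with one-dimensional slices. The constants $C$ in exponents are absolute.

\begin{lemma}\label{le:slice}
Suppose that $\widehat f_\tau$ is supported in
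$$
\{(\xi,k):|\xi|\le2\rho,\ k\in2\tau,\ |\xi-ak-\xi_0|\le\rho_*\},
$$
where $|a|,|\xi_0|\lesssim1$ and $R^{-1}\le\rho_*\lesssim\rho$. If $A\ge R^{\delta^2/3}$, then for every time interval $J$,
$$
\int_{\{t\in J\}}(\Br_Au)^3\,d\mu\lesssim_\delta R^{C\delta}\,(1+|J|\rho\rho_*)\,\rho_*^{1/2}\|f\|^3 .
$$
\end{lemma}

\begin{proof}
Let $W=c/(\rho\rho_*)$ with a small constant $c$. By subdivision and translation we may take $J=[0,W]$. Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and $\widehat\psi$ supported in $[-\frac12,\frac12]$.

On the Fourier supports, $\xi^2=(ak+\xi_0)^2+O(\rho\rho_*)$. So, for fixed $x$, Proposition \ref{pr:plane} applies to $v_\tau(y,t)=\psi(t/W)u_\tau(x,y,t)$, with $\phi(k)=-k^2-(ak+\xi_0)^2$ and $\varepsilon=\delta^2/6$. It gives
$$
\int_{\{t\in J\}}(\Br_Au)^3\,d\mu_x\lesssim_\delta R^{C\delta}G(x)^{3/2},\qquad
G(x)=W^{-1}\sum_\tau\|v_\tau\|_2^2 .
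$$
Conservation of mass gives $\int G\,dx\lesssim\|f\|^2$. Plancherel's theorem in $y$ and the Cauchy--Schwarz inequality in $\xi$ give $G\lesssim\rho_*\|f\|^2$. Integrating in $x$ proves the lemma.
\end{proof}

\begin{proposition}\label{pr:strip}
Let $A=R^{\delta^2}$. Suppose that $\widehat f_\tau$ is supported in $[-\rho,\rho]\times\frac32\tau$, and that $\mu$ is supported where $|x|\le4\rho R$ and $|y|,|t|\le4R$. Then
$$
\int(\Br_Au)^3\,d\mu\lesssim_\delta R^{C\sqrt\delta}\rho^{1/2}\|f\|^3 .
$$
\end{proposition}

\begin{proof}
Put $\delta_1=\sqrt\delta$ and $D=\lceil R^\delta\rceil$. Distances, angles and cubes refer to the coordinates $(x/\rho,y,t)$. For $S\le8R$ and $A'\ge R^{\delta^2/2}$, let $\mathcal C(S,A')$ be the best constant in
$$
I:=\int_B(\Br_{A'}u)^3\,d\mu\le\mathcal C(S,A')\rho^{1/2}\|f\|^3,
$$
over all cubes $B$ of side $S$, all $f$ and all $\mu$. For $S\le S_0:=\rho^{-2}R^{10\delta_1}$, Lemma \ref{le:slice} with $\rho_*=2\rho$ gives $\mathcal C\lesssim R^{C\delta_1}$. For $S>S_0$ we will prove
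\begin{equation}\label{eq:rec}
\mathcal C(S,A')\lesssim\mathcal C(S/D,A')+D^C\,\mathcal C(SR^{-\delta_1},A'/2)+R^{C\delta_1}.
\end{equation}
An iteration of \eqref{eq:rec} reaches $S_0$ in $O(1/\delta)$ steps, of which $O(1/\delta_1)$ use the second term. It therefore proves the proposition. Each step enlarges the Fourier supports by $O(S^{-1/2})=O(\rho R^{-5\delta_1})$. They thus remain inside $[-2\rho,2\rho]\times2\tau$ throughout the iteration, and we leave this dependence out of the notation.

Use the standard wave packet decomposition at scale $S$, as in \cite{G1,DGL}. Each $f_\tau$ is a sum of pieces $f_T$, with Fourier support in a disc of radius $O(S^{-1/2})$ about a point $(\xi_T,k_T)$. We have $\sum\|f_T\|_2^2\lesssim\|f_\tau\|_2^2$, and $\|\sum f_T\|_2^2\lesssim\sum\|f_T\|_2^2$ for every subfamily. On $B$, the solution $e^{it\Delta}f_T$ is negligible outside a tube $T$ of radius
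$$
r=R^\delta S^{1/2}/\rho
$$
and direction $(2\xi_T/\rho,2k_T,1)$. The tails total $O(R^{-100})\|f\|$ and are omitted.

Apply Lemma \ref{le:alg}(i) to the measure $1_B(\Br_{A'}u)^3\mu$, mollified at unit scale. Add to the zero set the $O(D)$ planes which cut $B$ into cubes of side $S/D$. The \emph{wall} is the $2r$-neighbourhood of the resulting variety. The \emph{cells} are the components of its complement, intersected with $B$ and with the wall removed.

\step{Case 1: The cells carry at least half of $I$.}
Let $I_i$ be the integral over the $i$-th cell, and let $f_i$ consist of the packets whose tubes meet that cell. Then
$$
I_i\lesssim D^{-3}I,\qquad I_i\le\mathcal C(S/D,A')\rho^{1/2}\|f_i\|^3 .
$$
The axis of a tube meets $O(D)$ components, so $\sum_i\|f_i\|^2\lesssim D\|f\|^2$. Writing $I_i=I_i^{1/3}I_i^{2/3}$ and summing gives
$$
I\lesssim I^{1/3}\big(\mathcal C(S/D,A')\rho^{1/2}\big)^{2/3}\|f\|^2 .
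$$
This is the first term of \eqref{eq:rec}.

\step{Case 2: The wall carries at least half of $I$.}
At the cost of a factor $O(D)$, we may treat the neighbourhood of a single nonsingular surface $Z$. Divide $B$ into cubes $B_j$ of side $S_1=SR^{-\delta_1}$. Note that
$$
r/S_1\le R^{-3\delta_1}\le K^{-2}.
$$
Call $T$ \emph{transverse} in $B_j$ if some point of $Z\cap2B_j$ lies within $10r$ of $T$ and the tangent plane there makes an angle greater than $r/S_1$ with $T$. Otherwise call $T$ \emph{tangent} in $B_j$. On $B_j$, separate the two types by the second inequality in \eqref{eq:br}.

By Lemma \ref{le:alg}(ii), a tube is transverse in $O(D^3)$ cubes. The transverse parts therefore contribute at most $D^C\mathcal C(S_1,A'/2)\rho^{1/2}\|f\|^3$.

For the tangent part we may fix $j$, since there are $O(R^{3\delta_1})$ cubes $B_j$. By Lemma \ref{le:alg}(iii), the wall in $B_j$ is covered by a family $\mathcal Q$ of cubes of side $r$ with
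\begin{equation}\label{eq:Q}
\#\mathcal Q\lesssim D^3(S/r)^2\le D^3\rho^2S .
\end{equation}
For $Q\in\mathcal Q$, let $f_{Q,\tau}$ be the sum of the tangent packets from $f_\tau$ whose tubes meet $Q$. Let $m_\tau(Q)$ be the sum of their squared norms. Let $n$ be the unit normal to $Z$ at a point within $2r$ of $Q$. On the Fourier support of every $f_{Q,\tau}$,
\begin{equation}\label{eq:plane}
|2n_1\xi/\rho+2n_2k+n_3|\lesssim r/S_1 .
\end{equation}

If $|n_1|\le K^{-2}$, then \eqref{eq:plane} confines $k$ to an interval of length $O(K^{-2})$. Only $O(1)$ of the $f_{Q,\tau}$ are nonzero, and the broad function vanishes. If $|n_1|>K^{-2}$, then \eqref{eq:plane} takes the form
$$
|\xi-ak-\xi_0|\le\rho_*,\qquad|a|,|\xi_0|\lesssim\rho K^2\le1,\qquad
\rho_*\sim\rho K^2r/S_1\le R^{C\delta_1}S^{-1/2}.
$$
Let $\tau^*$ maximize $m_\tau(Q)$. Discard the $O(1)$ intervals within distance $10/K$ of $\tau^*$; this lowers the broad parameter by $O(1)$. Let $m(Q)$ be the sum of the remaining $m_\tau(Q)$. Since $r\rho\rho_*\le R^{C\delta_1}$, Lemma \ref{le:slice} bounds the tangent contribution of $Q$ by
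\begin{equation}\label{eq:oneQ}
R^{C\delta_1}S^{-1/4}m(Q)^{3/2}.
\end{equation}

By the choice of $\tau^*$,
$$
m(Q)^2\le K^2\sum_{\dist(\tau,\tau')\ge10/K}m_\tau(Q)m_{\tau'}(Q).
$$
Two tubes from such $\tau$ and $\tau'$ make an angle $\gtrsim1/K$, so they share $O(K)$ cubes of $\mathcal Q$. Hence $\sum_Qm(Q)^2\lesssim K^3\|f\|^4$. By H\"older's inequality and \eqref{eq:Q}, the sum of \eqref{eq:oneQ} over $\mathcal Q$ is at most
$$
R^{C\delta_1}S^{-1/4}(\rho^2S)^{1/4}\|f\|^3=R^{C\delta_1}\rho^{1/2}\|f\|^3 .
$$
This is the last term of \eqref{eq:rec}.
\end{proof}

\section{Proof of the sufficiency parts of Theorems \ref{th1} and \ref{th2}}\label{s4}

We first treat the time during which a wave stays over a unit $x$-interval.

\begin{lemma}\label{le:short}
Let $1\le L\le N$, and let $f\in L^2(\R\times\T)$ have Fourier support in $\{|\xi|\le L,\ |k|\le N\}$. Then
$$
\Big\|\sup_{|t|\le1/L}|e^{it\Delta}f|\Big\|_{L^3([0,1]\times\T)}
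\lesssim_\varepsilon N^{1/3+\varepsilon}\|f\|_2 .
$$
\end{lemma}

\begin{proof}
Dilate space by $N$ and time by $N^2$. Put $\rho=L/N$, $R=N/\rho$ and $\T_N=\R/2\pi N\Z$. Then $N\le R\le N^2$, and $u=e^{it\Delta}f$ is a solution on $\R\times\T_N$ with $|\xi|\le\rho$ and $|k|\le1$. Fix a measurable function $t(x,y)\in[-R,R]$, periodic in $y$. For a function $G$ periodic in $y$, write
$$
\langle G\rangle=\int_0^N\int_{\T_N}G(x,y,t(x,y))\,dy\,dx .
$$
It suffices to show, for small $\delta$ and large $R$, that
\begin{equation}\label{eq:lin}
\langle|u|^3\rangle\lesssim_\delta R^{C\sqrt\delta}\|f\|_2^3 .
\end{equation}

We may assume that $k$ lies in a half-open interval of length one. Let $K=\lceil R^\delta\rceil$ and $A=R^{\delta^2}$. Subdivide the interval repeatedly into $K$ equal parts. Stop at the first generation $j_0$ with $K^{-j_0}\le\rho K^2$; then $K^{-j_0}\ge\rho$ and $j_0\le2/\delta$. Let $f_I$ and $u_I$ be the parts of $f$ and $u$ with $k\in I$. Let $\Br^I$ be the $A$-broad function of the family $(u_\tau)$, where $\tau$ now runs over the children of $I$. Iterating \eqref{eq:br} gives
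\begin{equation}\label{eq:iter}
|u|^3\lesssim_\delta R^{C\delta}\Big(\sum_{|I|>K^{-j_0}}(\Br^I)^3+\sum_{|I|=K^{-j_0}}|u_I|^3\Big).
\end{equation}
In each generation $\sum_I\|f_I\|_2^3\le\|f\|_2^3$. So it is enough to bound $\langle\cdot\rangle$ of each term by $R^{C\sqrt\delta}\|f_I\|_2^3$.

Let $I=[k_0,k_0+d)$ and $Y=Rd$, so that $Y/N=d/\rho\ge1$. Let $\mu$ be the image, under $(x,y)\mapsto(x,y,t(x,y))$, of Lebesgue measure on
$$
\{(x,y)\in[0,N]\times\R:\ |y-2k_0t(x,y)|\le4Y\}.
$$
Every point of $[0,N]\times\T_N$ has $\sim Y/N$ lifts in this set. Thus, for periodic $G\ge0$,
\begin{equation}\label{eq:lift}
\langle G\rangle\lesssim\frac\rho d\int G\,d\mu .
\end{equation}
The measure $\mu$ selects at most one point in each vertical column. Hence
\begin{equation}\label{eq:count}
\mu_x(E)\le|\{y:(y,t)\in E\text{ for some }t\}| .
\end{equation}

Let $\tau$ be a child of $I$, or let $\tau=I$ if $I$ belongs to the last generation. Regard $f_\tau$ as a function on $\R^2$ and put
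$$
g_\tau=P_\tau\big(1_{\{|y|\le R^\delta Y\}}f_\tau\big),
$$
where $P_\tau$ is a smooth multiplier in $k$, equal to $1$ on $\tau$ and supported in $\frac32\tau$. Then
\begin{equation}\label{eq:g}
\|g_\tau\|_{L^2(\R^2)}^2\lesssim R^\delta\,\frac d\rho\,\|f_\tau\|_2^2 .
\end{equation}
For $|t|\le R$ and $|y-2k_0t|\ge CY$, integration by parts bounds the kernel of $P_\tau e^{it\partial_y^2}$ by $C_n|\tau|(|\tau||y-2k_0t|)^{-n}$ for every $n$. Since $|\tau|Y\ge\rho N\ge1$, on the support of $\mu$ we have
$$
u_\tau=e^{it\Delta}g_\tau+O(R^{-100})\|f_\tau\|_2 .
$$

\step{Case 1: $I$ belongs to the last generation.}
Here $d/\rho\le K^2$. The measure $\mu$ lies on a graph over a ball of radius $O(R)$. Lemma \ref{le:DGL}, \eqref{eq:lift} and \eqref{eq:g} give $\langle|u_I|^3\rangle\lesssim R^{C\delta}\|f_I\|_2^3$.

\step{Case 2: $I$ belongs to an earlier generation.}
Here $\rho'=\rho/d\le K^{-2}$. Change variables to
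$$
(x',y',t')=\big(dx,\ d(y-2k_0t),\ d^2t\big),
$$
where $d$ denotes multiplication by the length of $I$. Then $|e^{it\Delta}g_\tau(x,y)|=d\,|e^{it'\Delta}g'_\tau(x',y')|$, where $\|g_\tau'\|_2=\|g_\tau\|_2$ and the $g'_\tau$ have the Fourier supports required in Proposition \ref{pr:strip}, with $\rho'$ in place of $\rho$.

The image of $\mu$ is supported where $|x'|\le\rho'R$ and $|y'|,|t'|\le4R$. A disc of radius $r$ in the $(y',t')$-plane pulls back to a set which meets vertical columns of total width $O(r/d^2)$. By \eqref{eq:count} and the Jacobian in $x$, the image of $\mu$ is $O(d^{-3})$ times a measure with one-dimensional slices. Proposition \ref{pr:strip}, \eqref{eq:lift} and \eqref{eq:g} therefore give
$$
\langle(\Br^I)^3\rangle\lesssim R^{C\sqrt\delta}\cdot\frac\rho d\cdot d^3d^{-3}
\Big(\frac\rho d\Big)^{1/2}\Big(\frac d\rho\Big)^{3/2}\|f_I\|_2^3
=R^{C\sqrt\delta}\|f_I\|_2^3 .
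$$
This proves \eqref{eq:lin}.
\end{proof}

\begin{theorem}\label{th3}
If $s>s(p)$, then \eqref{eq:max} holds.
\end{theorem}

\begin{proof}
Let $\widehat f$ be supported in $\{|\xi|,|k|\le N\}$, and put $u=e^{it\Delta}f$. We first show that
\begin{equation}\label{eq:N}
\Big\|\sup_{0\le t\le1}|u|\Big\|_{L^3([0,1]\times\T)}\lesssim_\varepsilon N^{1/3+\varepsilon}\|f\|_2 .
\end{equation}
The part with $|\xi|\le1$ is covered by Lemma \ref{le:short}. At the cost of a factor $\log N$, we may assume that $L/2\le|\xi|\le L$, with $L$ dyadic.

For each fixed $x$, Plancherel's theorem in $y$ and $t$ gives
$$
\int_\R\int_\T|u(x,y,t)|^2\,dy\,dt\lesssim L^{-1}\|f\|_2^2 .
$$
Divide $[0,1]$ into intervals $J$ of length $1/L$. By averaging, we can choose $t_J\in J$ so that
$$
\sum_J\|1_{\{|x|\le N^\varepsilon\}}u(t_J)\|_2^2\lesssim N^\varepsilon\|f\|_2^2 .
$$
Let $f_J=P(1_{\{|x|\le N^\varepsilon\}}u(t_J))$, where $P$ is a smooth multiplier equal to $1$ for $|\xi|\le L$ and supported in $|\xi|\le2L$. For $|t|\le1/L$, the kernel of $Pe^{it\partial_x^2}$ is $O(L(L|x|)^{-n})$ when $|x|\ge10$. Hence
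$$
u=e^{i(t-t_J)\Delta}f_J+O(N^{-100})\|f\|_2\quad\text{on }[0,1]\times\T\times J .
$$
Apply Lemma \ref{le:short} to $f_J$ on $O(1)$ time intervals. The cube of the left side of \eqref{eq:N} is then at most a constant times
$$
N^{1+3\varepsilon}\sum_J\|f_J\|_2^3+\|f\|_2^3\lesssim N^{1+5\varepsilon}\|f\|_2^3 .
$$
This proves \eqref{eq:N}.

By H\"older's inequality, the same bound holds in $L^p$ for $p\le3$. For $p>3$, interpolation with $\|u\|_\infty\lesssim N\|f\|_2$ gives the factor $N^{1-2/p+\varepsilon}$. Summing over dyadic $N$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}(i)]
Let $f=\sum_Nf_N$ be the Littlewood--Paley decomposition. Each $e^{it\Delta}f_N$ is continuous in $t$. By \eqref{eq:N} and translation in $x$,
$$
\sum_N\sup_{0\le t\le1}|e^{it\Delta}f_N|<\infty\quad\text{almost everywhere}.
$$
At every such point the series defining $e^{it\Delta}f$ converges uniformly in $t$. Its sum is therefore continuous at $t=0$.
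\end{proof}

\section{Proof of the necessity parts of Theorems \ref{th1} and \ref{th2}}\label{s5}

\subsection{Counterexample in the range \texorpdfstring{$s<1/3$}{s < 1/3}}

For an integer $m\ge4$, define
$$
f_m(x,y)=\frac1m\sum_{j=0}^{m-1}\int_0^me^{i((m^2+\xi)x+(m^3+j)y)}\,d\xi .
$$
Then $\|f_m\|_{H^s}\sim m^{3s}$ and $|e^{it\Delta}f_m|\le m$. Up to a factor of modulus one,
\begin{equation}\label{eq:helix}
e^{it\Delta}f_m(x,y)=\frac1m\sum_{j=0}^{m-1}\int_0^m
e^{i(\xi(x-2m^2t)+j(y-2m^3t)-t(\xi^2+j^2))}\,d\xi .
\end{equation}
This is a packet of width $1/m$ moving along a helix of pitch $2\pi/m$. Let
$$
E_m=\Big\{(x,y):\tfrac18\le x\le\tfrac14,\ \dist(y-mx,2\pi\Z)\le\tfrac14\Big\},
\qquad|E_m|=\tfrac1{16}.
$$
For $(x,y)\in E_m$, choose $t$ with $y-2m^3t\in2\pi\Z$ and $|2m^3t-mx|\le\frac14$. Then $0<t<1/(4m^2)$, and the phase in \eqref{eq:helix} is within $\frac34$ of $2\pi\Z$. Consequently,
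\begin{equation}\label{eq:big}
\sup_{0<t<m^{-2}}|e^{it\Delta}f_m|>m/2\quad\text{on }E_m .
\end{equation}
Thus \eqref{eq:max} requires $m\lesssim m^{3s}$, that is, $s\ge1/3$.

\subsection{Counterexample in the range \texorpdfstring{$s<1-2/p$}{s < 1-2/p}}

Let $\widehat f$ be the indicator function of $\{N\le\xi\le2N,\ N\le k\le2N\}$. Then $\|f\|_{H^s}\sim N^{1+s}$, while $|f|\gtrsim N^2$ on $[0,c/N]^2$. Taking $t=0$ in \eqref{eq:max} gives $N^{2-2/p}\lesssim N^{1+s}$, so $s\ge1-2/p$. This completes the proof of Theorem \ref{th1}.

\subsection{Divergence on a set of positive measure}

Let $0\le s<1/3$ and fix $3s<\gamma<1$. By \eqref{eq:big} and compactness, there is a finite set $\mathcal T_m\subset(0,m^{-2})$ such that $\max_{t\in\mathcal T_m}|e^{it\Delta}f_m|>m/2$ on $E_m$. Put
$$
f=\sum_jm_j^{-\gamma}f_{m_j},
$$
where $m_j$ increases so rapidly that $f\in H^s$ and
$$
\sum_{i<j}m_i^{1-\gamma}\le\tfrac14m_j^{1-\gamma},\qquad
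\#\mathcal T_{m_j}\,\Big\|\sum_{i>j}m_i^{-\gamma}f_{m_i}\Big\|_2^2\le2^{-j}.
$$
By unitarity and Chebyshev's inequality, outside a set of measure $2^{-j}$ the terms with $i>j$ contribute at most $1$ at every time in $\mathcal T_{m_j}$. On the rest of $E_{m_j}$,
$$
\max_{t\in\mathcal T_{m_j}}|e^{it\Delta}f|\ge\tfrac14m_j^{1-\gamma}-1 .
$$
The sets $E_{m_j}$ lie in $[0,1]\times\T$, so their upper limit has measure at least $1/16$. By the Borel--Cantelli lemma, at almost every point of this upper limit $e^{it\Delta}f$ is unbounded along $\bigcup_j\mathcal T_{m_j}$. These times form a sequence tending to zero, which proves Theorem \ref{th2}(ii).

\end{document}
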